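\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\GL}{GL}
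\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Frac}{Frac}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Compact $4$-manifolds need not have topological spines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A topological spine of a compact manifold is a subset, homeomorphic to a closed manifold and possibly wild at every point, whose inclusion is a homotopy equivalence. For every closed surface other than $S^2$ and $\RP^2$, we construct compact smooth $4$-manifolds that are homotopy equivalent to the surface and have no topological spine. There are similar examples in codimension two in every higher even dimension. The obstruction is a Fox--Milnor condition over a non-archimedean field, which holds for arbitrary continuous embeddings.
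\end{abstract}

\maketitle

\section{Introduction}

Throughout, an \emph{embedding} of a closed manifold is just an injective continuous map, with no tameness assumed. Let $W$ be a compact manifold with the homotopy type of a closed manifold of smaller dimension. A \emph{topological spine} of $W$ is an embedded closed manifold $S\subseteq W$ whose inclusion is a homotopy equivalence.

Much is known about spines that satisfy a regularity condition. Feller, Miller, Nagel, Orson, Powell, and Ray~\cite{FMNOPR} determined which knot traces have a locally flat spine whose complement has abelian fundamental group. Orson and Powell~\cite{OP} proved that such a spine is unique up to isotopy, in any compact $4$-manifold homotopy equivalent to $S^2$. In the negative direction, Matsumoto~\cite{Mat75} found in 1975 a compact $4$-manifold, homotopy equivalent to the torus, with no piecewise linear spine. However, Giffen's shift-spinning construction shows that Matsumoto's obstruction can be evaded by a wild torus; see~\cite[Chapter~6]{DV}. This leaves the basic existence question of whether wild embeddings are flexible enough to provide a spine in every case. We show that they are not.

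\begin{theorem}\label{thm:A}
Let $\Sigma$ be a closed, connected surface with $\chi(\Sigma)\leq 0$. There are infinitely many homeomorphism types of compact, smooth, oriented $4$-manifolds $X\simeq\Sigma$ that have no topological spine. If $\Sigma$ is orientable, the self-intersection number of a generator of $H_2(X)$ can be any prescribed integer.
\end{theorem}

To our knowledge these are the first compact manifolds, in any dimension, that have the homotopy type of a closed manifold of codimension two but contain no topological spine. Each is built from a $1$-handlebody by attaching a single $2$-handle. The failure can be made as large as one likes, and it persists in high dimensions.

\begin{theorem}\label{thm:B}
For all $h\geq g\geq 2$ there is a compact, smooth, oriented $4$-manifold $X$, homotopy equivalent to the closed orientable surface of genus $g$, in which every embedded closed, connected, orientable surface of genus at most $h$ is null-homologous.
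\end{theorem}

\begin{theorem}\label{thm:C}
Let $q\geq 3$, and let $M$ be a closed, connected, oriented, smooth $(2q-2)$-manifold with $b_1(M)\geq 2$. There is a compact, smooth, oriented $2q$-manifold $W\simeq M$ that has no topological spine.
\end{theorem}

To state the obstruction, let $\cO$ be either the ring $\Z_2$ of $2$-adic integers with the trivial involution, or $\Q[[s]]$ with the involution $\ol{s}=-s$. Write $\varpi$ for $2$ or $s$ respectively, and $K=\cO[1/\varpi]$ for the fraction field. A \emph{character} of a space $Y$ is a homomorphism $\omega\colon H_1(Y;\Z)\to 1+\varpi\cO$ with $\omega\ol{\omega}=1$. Give $\Lambda=K[\Z^d]=K[x_1^{\pm1},\dots,x_d^{\pm1}]$ the involution that extends the one on $K$ and inverts each $x_j$. The symbol $\doteq$ denotes equality up to a unit.

\begin{theorem}\label{thm:D}
Let $q\geq 2$ and let $W$ be a compact, connected, oriented, smooth $2q$-manifold with a topological spine of codimension two. Let $\phi\colon\pi_1(W)\to\Z^d$ be a homomorphism and let $\omega$ be a character of $\partial W$ that does not extend to $W$. Then $H_{q-1}(\partial W;\Lambda)$, with coefficients twisted by $\omega\otimes\phi$, is a torsion module, and its order $\Delta$ satisfies
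\[
\Delta\doteq\Phi\cdot\ol{\Phi}\qquad\text{for some }\Phi\in\Lambda.
\]
\end{theorem}

This is a version of the Fox--Milnor condition~\cite{FM}, in which it is essential that $K$ be complete. For example $1-4(x+x^{-1})$ is irreducible over $\Q$, but it has the required factorisation over $\Q_2$, because its two roots have different $2$-adic absolute values. This leaves room for Giffen's surfaces, which are wild along a circle. On the other hand
\[
1-4(x+x^{-1}+y+y^{-1})
\]
is irreducible over every field of characteristic zero. This is the polynomial behind Theorem~\ref{thm:A}.

The difficulty in proving Theorem~\ref{thm:D} is that a wild spine $S$ has no compact exterior to which Poincar\'e duality could be applied. We triangulate the open complement $W\sm S$, and use infinite chains whose coefficients tend to zero in a Banach algebra over $K$. Modulo~$\varpi$ a character is trivial, so Alexander duality computes the local homology of the complement near $S$, no matter how wild $S$ is. We lift this information to an approximate chain contraction near $S$, whose error can be removed by a geometric series. It follows that the completed chain complex is homotopy finite and satisfies Poincar\'e--Lefschetz duality (Theorem~\ref{thm:duality}). It then serves as a substitute for the exterior.

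Our results should be compared with the piecewise linear theory of Cappell and Shaneson. They proved that a homotopy equivalence from a closed oriented PL $(n-2)$-manifold to a compact oriented PL $n$-manifold, $n\geq5$, is homotopic to a PL embedding if $n$ is odd or if the manifolds are simply connected~\cite{CS76}. So the parity in Theorem~\ref{thm:C} is necessary, as is some hypothesis on the fundamental group. For even $n\geq 6$ they constructed manifolds with no PL spine~\cite{CS77}. Wild embeddings in these dimensions were studied by Matsumoto~\cite{Mat79}.

In dimension four, Levine--Lidman~\cite{LL} and Hayden--Piccirillo~\cite{HP} found compact manifolds homotopy equivalent to $S^2$ with no PL spine. The examples of Hayden--Piccirillo have topological spines, and Kim--Ruberman~\cite{KR} showed the same for infinitely many of those of Levine--Lidman. Belegradek--Liu~\cite{BL} studied the gap between PL and smooth spines. The closest precedent that we know for a nonexistence theorem allowing wild embeddings is due to Venema~\cite{Ven}, who showed that a \emph{noncompact} $4$-manifold from~\cite{MV} has no compact core and no topological spine. Our method needs an infinite fundamental group. It does not decide whether every compact $4$-manifold homotopy equivalent to $S^2$ or $\RP^2$ has a topological spine; see~\cite{LV} and Remark~\ref{rem:finite}.

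Several ingredients have classical models. The use of Alexander duality to extract nilpotent information from a wild embedding goes back to Stallings~\cite{Sta}. Our control condition is that of continuously controlled algebra~\cite{ACFP}, and the finiteness argument is in the spirit of Cartan--Serre~\cite{CaSe} and Kiehl~\cite{Kie}. The linking form argument in Lemma~\ref{lem:linking} is familiar from bounds on the slice genus~\cite{Gil}. The examples are built by the clasping technique of Levine~\cite{Lev} and Wall~\cite{Wall}, which was applied to spines in~\cite{KR}.

\subsection*{Organisation}
Section~\ref{sec:algebra} contains the algebra that we need. In Section~\ref{sec:local} we study the complement of a wild submanifold near the submanifold. In Section~\ref{sec:duality} we prove the duality theorem and deduce Theorem~\ref{thm:D}. The manifolds are constructed in Section~\ref{sec:construction}, and Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:C} are proved in Section~\ref{sec:proofs}.

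\section{Elements of non-archimedean algebra}\label{sec:algebra}

Let $\cO$, $\varpi$, and $K$ be as in the introduction. Write $k=\cO/\varpi$ and normalise the absolute value on $K$ by $|\varpi|=1/2$.

\begin{definition}
A \emph{coefficient algebra} is a commutative $K$-algebra $A$ that is an integral domain and is complete for a submultiplicative ultrametric $K$-algebra norm, together with an isometric involution extending that of $K$, and a continuous $K$-algebra homomorphism $\epsilon\colon A\to K$.
\end{definition}

For a countable set $I$, let $\ell^\infty(I)$ be the module of bounded functions $I\to A$, with the supremum norm, and let $c_0(I)$ be the closure of the finitely supported functions. The continuous $A$-linear dual of $c_0(I)$ is $\ell^\infty(I)$. Call a matrix over $A$ \emph{admissible} if its entries are bounded and each row and each column has finitely many nonzero entries. An admissible matrix acts on both $c_0$ and $\ell^\infty$. Since the norm is ultrametric, its operator norm is at most the supremum $\|\cdot\|$ of the norms of its entries. A matrix is \emph{finite} if it has finitely many nonzero entries.

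A \emph{perfect complex} will mean a bounded chain complex of finitely generated projective modules. We topologise such modules as summands of free modules. Every $A$-linear map from one of them to a Banach module is continuous.

\begin{lemma}\label{lem:fredholm}
Let $C$ be a chain complex, concentrated in degrees $0,\dots,n$, with $C_j=c_0(I_j)$ and with admissible differentials. Suppose that there are admissible matrices $P$, of degree one, and $E,F$, of degree zero, such that
\[
\partial P+P\partial=\Id-E-F,\qquad \|E\|<1,\qquad F\text{ is finite.}
\]
\begin{enumerate}
\item\label{item:fred1} The complex $C$ is chain equivalent to a perfect complex, by continuous maps and homotopies.
\item\label{item:fred2} The inclusion $c_0(I_*)\to\ell^\infty(I_*)$ of cochain complexes, with the transposed differentials, is an isomorphism on cohomology.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item:fred1} Say that an operator has finite rank if it factors continuously through a finitely generated free module. These operators form a two-sided ideal, which contains $F$. The operator $U=\Id-E$ is invertible, by the geometric series. It commutes with $\partial$ modulo the ideal, since $U-F$ is a chain map. Therefore
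\[
T=\Id-\partial PU^{-1}-PU^{-1}\partial
\]
is a chain map of finite rank, and it is continuously homotopic to the identity.

Factor $T\colon C_j\to C_j$ as $a_jb_j$, where $b_j\colon C_j\to G_j$ and $a_j\colon G_j\to C_j$ are continuous and $G_j$ is finitely generated and free. Put $d_j=b_{j-1}\partial a_j$. Then $d^2=b\partial T\partial a=0$. The maps
\[
u_j=b_jT^{n-j}\colon C_j\to G_j,\qquad v_j=T^ja_j\colon G_j\to C_j
\]
are chain maps, and $vu=T^{n+1}$ is continuously homotopic to the identity. Thus $C$ is finitely dominated. By~\cite[\S3]{Ran}, a finitely dominated complex is chain equivalent to a perfect complex $D$. Let $\iota\colon D\to C$ and $\pi\colon C\to D$ be homotopy inverse. Then $\pi vu$ is a continuous homotopy inverse for $\iota$. A homotopy $\iota\pi v\simeq v$ has domain $G$, so it is continuous, and hence $\iota(\pi vu)\simeq vu\simeq\Id_C$ continuously. The map $\iota$ and the homotopy $(\pi vu)\iota\simeq\Id_D$ are automatically continuous.

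\eqref{item:fred2} The transposed matrices act on the quotient complex $\ell^\infty(I_*)/c_0(I_*)$, and $F^T$ acts as zero. So on the quotient $\Id-E^T$ is a cochain map that is both null-homotopic and invertible. Hence the quotient is acyclic.
\end{proof}

Next we recall what duality says about linking forms. Let $B$ be a commutative ring with involution. For a perfect complex $D$ over $B$, write $H^*(D)$ for the cohomology of the conjugate dual complex. A representation into $\GL_r(B)$, or the associated local system, is \emph{unitary} if it preserves a nonsingular hermitian form. Let $Y$ be a closed oriented $(n-1)$-manifold with a unitary local system $\cL$. The form identifies the cochain complex of $Y$ with the conjugate dual of $C_*(Y;\cL)$. Write $\PD\colon H^j(Y;\cL)\to H_{n-1-j}(Y;\cL)$ for Poincar\'e duality.

\begin{definition}
An \emph{algebraic filling} of $(Y,\cL)$ consists of a perfect complex $D$, a chain map $i\colon C_*(Y;\cL)\to D$, and isomorphisms $H^j(D)\cong H_{n-j}(D,Y)$, under which the connecting homomorphism $H_{n-j}(D,Y)\to H_{n-j-1}(Y;\cL)$ corresponds to $\pm\PD\circ\, i^*$. Here $H_*(D,Y)$ is the homology of the mapping cone of $i$.
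\end{definition}

Algebraic fillings can be localised at any prime ideal that is preserved by the involution.

\begin{lemma}\label{lem:linking}
Suppose that $n=2q$, that $B$ is a discrete valuation ring, and that the module $H=H_{q-1}(Y;\cL)$ is torsion. Let $D$ be an algebraic filling. Then there is a submodule $L\subseteq H$ such that, with respect to the linking form, $L\subseteq L^\perp$ and $L^\perp/L$ is generated by $\rank H_q(D,Y)$ elements.
\end{lemma}

\begin{proof}
Write $T$ for the torsion submodule. For any perfect complex $D$ over $B$, the universal coefficient theorem gives a natural nonsingular pairing
\[
\langle-,-\rangle\colon TH^q(D)\times TH_{q-1}(D)\to\Frac(B)/B.
\]
The linking form on $H$ is $(\PD(u),y)\mapsto\langle u,y\rangle$, so in particular it is nonsingular. Let $L=\PD i^*(TH^q(D))$. Since $\langle i^*v,y\rangle=\langle v,i_*y\rangle$, we have $L^\perp=\ker i_*$. By exactness this kernel is the image of $H_q(D,Y)$, which is $\PD i^*(H^q(D))$. So $L\subseteq L^\perp$, and $L^\perp/L$ is a quotient of the free module $H^q(D)/TH^q(D)$.
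\end{proof}

Finally we compare $\Lambda$ with its completions. For $m\geq0$ let
\[
A_m=\Big\{\sum_{v\in\Z^d}a_vx^v \;\Big|\; a_v\in K,\ |a_v|\,2^{m(|v_1|+\dots+|v_d|)}\to0\Big\},
\]
normed by the maximum of these quantities. The involution extends from $\Lambda$, and we set $\epsilon(x_j)=1$. The norm on $A_0$ is multiplicative, so the rings $A_m\subseteq A_0$ are domains, and hence coefficient algebras. They are the affinoid algebras of the polyannuli $2^{-m}\leq|x_j|\leq2^m$, which form an admissible cover of the rigid analytic torus. In particular $A_m$ is a regular Noetherian ring, flat over $A_{m+1}$ and over $\Lambda$; see~\cite{BGR} and~\cite[\S5]{Con}.

\begin{lemma}\label{lem:prime}
Let $p\in\Lambda$ be irreducible, with $\ol{p}\doteq p$. For some $m$ there is a prime ideal $\fp=\ol{\fp}$ of $A_m$ such that $\fp\cap\Lambda=(p)$ and $(A_m)_\fp$ is a discrete valuation ring with uniformiser~$p$.
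\end{lemma}

\begin{proof}
Let $\Pi_m$ be the finite set of primes of $A_m$ that are minimal over $p$. By flatness, contraction defines maps $\Pi_m\to\Pi_{m+1}$, and these commute with the involution. The analytification of an irreducible $K$-variety is irreducible, meaning that its normalisation is connected~\cite[Theorem~2.3.1]{Con}. For the variety $\{p=0\}$, this normalisation is the increasing admissible union of the normalisations of the affinoids associated with $A_m/(p)$, whose connected components are indexed by $\Pi_m$. Thus the direct limit of the sets $\Pi_m$ is a single point. Choose an element $\fq$ of some $\Pi_m$. After increasing $m$, the primes $\fq$ and $\ol{\fq}$ have the same image $\fp$, and so $\fp=\ol{\fp}$.

The prime $\fp$ has height one, so $(A_m)_\fp$ is a discrete valuation ring, and $\fp\cap\Lambda=(p)$ by flatness. If every $x_j\,\partial p/\partial x_j$ were divisible by $p$, then by comparing Newton polytopes each would be a scalar multiple of $p$. In characteristic zero this would make $p$ a monomial. So one of the derivations $x_j\,\partial/\partial x_j$ of $(A_m)_\fp$ sends $p$ to a unit. Hence $p$ does not lie in the square of the maximal ideal.
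\end{proof}

\section{Local properties of wild complements}\label{sec:local}

In this section and the next we use the following notation. Let $W$ be a compact, connected, oriented, smooth $n$-manifold, $n\geq4$, with boundary $Y$. Let $S$ be an embedded closed, connected $(n-2)$-manifold in the interior of $W$, and write $V=W\sm S$. Let $\omega$ be a character of $V$ that does not extend to $W$, and write $\cO_\omega$ for the associated local system. Note that $\cO_\omega/\varpi$ is the constant system $k$. An arbitrary embedded closed manifold can be pushed into the interior using a collar, and we will do this without comment.

The next lemma is all that we need to know about the embedding. The important point is that $a$ does not depend on $m$.

\begin{lemma}\label{lem:local}
There is a nonzero $a\in\cO$ with the following property. For every $m\geq1$, every $v\in S$, and every neighbourhood $U$ of $v$ in $W$, there is a neighbourhood $U'\subseteq U$ of $v$ such that $a$ annihilates the image of
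\[
H_*(U'\sm S;\cO_\omega/\varpi^m)\to H_*(U\sm S;\cO_\omega/\varpi^m).
\]
\end{lemma}

\begin{proof}
For open subsets $U$ of the interior of $W$, and constant coefficients, Alexander duality gives isomorphisms $H_i(U,U\sm S)\cong H^{n-i}_c(U\cap S)$ that are natural in $U$. In particular $H_1(W,V;\Z)=0$ and $H_2(W,V;\Z)\cong H^{n-2}(S;\Z)$ is cyclic. Let $\mu\in H_1(V;\Z)$ be the boundary of a generator. Then $H_1(W;\Z)=H_1(V;\Z)/\langle\mu\rangle$. Since $\omega$ does not extend, the element $a=\omega(\mu)-1$ is nonzero.

As $S$ is a manifold, we can choose open balls $U\supseteq U_0\supseteq U_1\supseteq\cdots$ about $v$ such that $U_0\cap S$ lies in a coordinate chart of $S$, and each inclusion $U_{j+1}\cap S\to U_j\cap S$ is null-homotopic. Orient the chart and write $V_j=U_j\sm S$. Alexander duality, followed by Poincar\'e duality in $U_j\cap S$, gives isomorphisms
\[
\wt H_i(V_j)\cong H_{i-1}(U_j\cap S)
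\]
that are natural in $j$. The class of $H_1(V_0;\Z)$ corresponding to the point $v$ maps to $\pm\mu$, and it generates the image of $H_1(V_1;\Z)$. Let $\ell\colon V_1\to S^1$ represent the augmentation $H_1(V_1;\Z)\cong H_0(U_1\cap S;\Z)\to\Z$. It follows that $\cO_\omega|_{V_1}$ is pulled back along $\ell$ from a local system on $S^1$ with monodromy $\omega(\mu)^{\pm1}$.

For $j\geq1$ let $R^m_j$ be the relative homology of the map $\ell\colon V_j\to S^1$, with coefficients in this system modulo $\varpi^m$. The map $H_*(V_j;k)\to H_*(S^1;k)$ is onto, and up to a shift its kernel is $\wt H_*(U_j\cap S;k)$. Therefore $R^1_{j+1}\to R^1_j$ is zero. There are natural exact sequences $R^1_j\to R^m_j\to R^{m-1}_j$, and we claim that $R^m_{j+m}\to R^m_j$ is zero. By induction on $m$, an element of $R^m_{j+m}$ vanishes in $R^{m-1}_{j+1}$. So its image in $R^m_{j+1}$ comes from $R^1_{j+1}$, and hence vanishes in $R^m_j$. This proves the claim.

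Now take $U'=U_{m+1}$. The twisted homology of $S^1$ is annihilated by $a$. So for any $z\in H_*(V_{m+1};\cO_\omega/\varpi^m)$, the class $az$ is the boundary of an element of $R^m_{m+1}$. By the claim, $az$ vanishes in $V_1\subseteq U\sm S$.
\end{proof}

Fix a Riemannian metric on $W$. Choose a smooth, locally finite triangulation $\cT$ of $V$, subdivided so that for each $\delta>0$ only finitely many simplices have diameter greater than~$\delta$. By local finiteness, all but finitely many simplices lie within $\delta$ of $S$. Orient the simplices, and choose generators for the fibres of $\cO_\omega$ by transporting one fixed generator along paths in~$V$. This gives bases for the simplicial chain modules $C_j(\cT;\cO_\omega)$.

\begin{definition}
A matrix $M=(M_{\tau\sigma})$, indexed by simplices of $\cT$, is \emph{controlled} if for each $\delta>0$ there are only finitely many pairs $(\tau,\sigma)$ with $M_{\tau\sigma}\neq0$ and $\diam(\sigma\cup\tau)>\delta$. We write $M\equiv M'$ if $M-M'$ is finite.
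\end{definition}

Each simplex is at positive distance from $S$, so a controlled matrix has finitely many nonzero entries in each row and column. Sums and products of controlled matrices are controlled, and they respect the relation $\equiv$. The differential $\partial$ is controlled.

\begin{proposition}\label{prop:contraction}
For every $m\geq1$ there are controlled matrices over $\cO$, namely $H$ of degree one and $E_0$ of degree zero, such that on $C_*(\cT;\cO_\omega)$
\[
\partial H+H\partial\equiv a^{n+1}\Id-\varpi^mE_0.
\]
\end{proposition}

\begin{proof}
Work first over $\cO/\varpi^m$. We claim that if $Z\colon C_j\to C_j$ is controlled and $\partial Z\equiv0$, then there is a controlled $H_j\colon C_j\to C_{j+1}$ with $\partial H_j\equiv aZ$.

By Lemma~\ref{lem:local} and compactness of $S$, for each $\delta>0$ there is a $\delta'>0$ such that, whenever a cycle $z$ of $V$ lies in the $\delta'$-ball about a point of $S$, the cycle $az$ bounds in the intersection of $V$ with the $\delta$-ball about that point. If $z$ is simplicial, then $az$ bounds a simplicial chain in the union of the closed simplices that meet the $\delta$-ball. The diameter of this union tends to zero with $\delta$, uniformly in the centre.

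Enumerate the $j$-simplices as $\sigma_1,\sigma_2,\dots$. For large $l$ the chain $Z\sigma_l$ is a cycle, and $\sigma_l\cup\supp Z\sigma_l$ lies in a ball centred on $S$ whose radius tends to zero as $l\to\infty$. So for large $l$ we can choose finite chains $H_j\sigma_l$ with boundary $aZ\sigma_l$ and with $\diam(\sigma_l\cup\supp H_j\sigma_l)\to0$. Setting the remaining columns of $H_j$ equal to zero proves the claim.

Suppose that controlled $H_0,\dots,H_{j-1}$ have been defined, with $\partial H+H\partial\equiv a^j\Id$ in degrees less than $j$. For $j=0$ this is vacuous. The matrix $Z=a^j\Id-H_{j-1}\partial$ on $C_j$ satisfies
\[
\partial Z\equiv a^j\partial-(a^j\Id-H_{j-2}\partial)\partial=0.
\]
Choose $H_j$ using the claim, and multiply $H_0,\dots,H_{j-1}$ by $a$. This continues the induction. After degree $n$ we have $\partial H+H\partial\equiv a^{n+1}\Id$ over $\cO/\varpi^m$.

Lift the entries of $H$ to $\cO$, lifting zero to zero. Then $a^{n+1}\Id-\partial H-H\partial$ is controlled, and all but finitely many of its entries are divisible by $\varpi^m$.
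\end{proof}

\section{Duality for completed chain complexes}\label{sec:duality}

We keep the notation of Section~\ref{sec:local}. Let $A$ be a coefficient algebra, and let
\[
\rho\colon\pi_1(W)\to\GL_r(A)
\]
be a unitary representation such that $\epsilon\circ\rho$ is trivial. The image of $\rho$ is not required to be bounded, and it will not be in the applications. Let $\cL$ be the unitary local system $\omega\otimes\rho$ on~$V$.

\begin{theorem}\label{thm:duality}
The pair $(Y,\cL|_Y)$ has an algebraic filling $D$ over $A$ such that, for all $j$,
\[
\rank_AH_j(D,Y)\leq r\cdot\dim_kH^{n-j}(W,S;k).
\]
\end{theorem}

\begin{proof}
\emph{The completed complex.} Identify each fibre of the local system $\rho$ with $A^r$, by transport along a shortest path in $W$ from a base point. Loops of bounded length in $W$ represent only finitely many elements of $\pi_1(W)$. So there is a constant $\Theta$ that bounds the entries of the transport matrix along every shortest path in $W$.

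We now have bases for $C_*(\cT;\cL)$, with $r$ elements for each simplex. Let $\wh C(\cT)$ be the complex of chains whose coefficients tend to zero. To see that it is well-defined, note that all but finitely many simplices lie in small convex balls in $W$. Within such a simplex, transport for $\rho$ agrees with transport along a shortest path, while transport for $\omega$ is always multiplication by a unit of $\cO$. So the differential is admissible.

\emph{Finiteness.} For a controlled matrix $M$ over $\cO$, let $M^\rho$ be the block matrix whose $(\tau,\sigma)$ block is $M_{\tau\sigma}$ times the transport for $\rho$ along a chosen shortest path in $W$ from the barycentre of $\sigma$ to that of $\tau$. This matrix is admissible and $\|M^\rho\|\leq\Theta$. Short loops in $W$ are null-homotopic, so $(MM')^\rho\equiv M^\rho(M')^\rho$. Likewise $\partial^\rho$ differs from the differential of $\wh C(\cT)$ by a finite matrix.

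Choose $m$ so that $2^{-m}\Theta<|a|^{n+1}$, and take $H$ and $E_0$ from Proposition~\ref{prop:contraction}. Set
\[
P=a^{-n-1}H^\rho,\qquad E=a^{-n-1}\varpi^mE_0^\rho.
\]
Then $\|E\|<1$ and $\partial P+P\partial\equiv\Id-E$ on $\wh C(\cT)$. By Lemma~\ref{lem:fredholm}\eqref{item:fred1} there is a continuous chain equivalence from $\wh C(\cT)$ to a perfect complex $D$. Let $i$ be its restriction to $C_*(Y;\cL)$.

The hermitian form identifies the continuous conjugate dual of $\wh C(\cT)$ with the complex of bounded cochains, so this complex computes $H^*(D)$. By Lemma~\ref{lem:fredholm}\eqref{item:fred2}, $H^*(D)$ is also computed by the complex $\wh C^*(\cT)$ of cochains that tend to zero. In both descriptions $i^*$ is restriction to $Y$.

\emph{Duality.} Let $\cT^*$ be the dual cell decomposition of $V$. It has an $(n-j)$-cell $\sigma^*$ for each $j$-simplex $\sigma$. When $\sigma\subseteq Y$ it also has an $(n-j-1)$-cell $\sigma^*\cap Y$, which is the dual of $\sigma$ in~$Y$. When $\sigma\not\subseteq Y$ the cell $\sigma^*$ misses $Y$. Let $\cT'$ be the barycentric subdivision, which subdivides both $\cT$ and $\cT^*$. The diameters of the cells of $\cT'$ and $\cT^*$ tend to zero, so $\wh C(\cT')$ and $\wh C(\cT^*)$ are defined as above.

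The subdivision maps $C_*(\cT;\cL)\to C_*(\cT';\cL)\leftarrow C_*(\cT^*;\cL)$ are chain equivalences. By the acyclic carrier theorem, we may take these maps, their inverses, and the homotopies to be carried by the closed cells of $\cT$ and of $\cT^*$ respectively. They preserve $Y$, and each block of their matrices is an integer multiple of a transport matrix within a closed cell. Integers have absolute value at most one in $K$, so all of these matrices are admissible. Hence they define chain equivalences between the completed complexes, compatible with $Y$.

The correspondence $\sigma\mapsto\sigma^*$ is a bijection of bases that, up to signs, identifies the finitely supported cochains on $\cT$ with $C_{n-*}(\cT^*,Y;\cL)$. It therefore also identifies their completions. We obtain
\[
H^j(D)\cong H^j(\wh C^*(\cT))\cong H_{n-j}(\wh C(\cT^*),Y)\cong H_{n-j}(\wh C(\cT),Y)\cong H_{n-j}(D,Y).
\]
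The part of $\partial\sigma^*$ lying in $Y$ is $\pm\sigma^*\cap Y$. So under these isomorphisms the connecting homomorphism is, up to sign, restriction to $Y$ followed by Poincar\'e duality. Thus $D$ is an algebraic filling.

\emph{The rank estimate.} Continuous $A$-linear maps between the modules $c_0(I)$ are given by matrices, and applying $\epsilon$ to the entries respects composition. Apply $\epsilon$ to the equivalence $\wh C(\cT)\simeq D$. Since $\epsilon\circ\rho$ is trivial, we find that the mapping cone of $i$, tensored with $K$ along $\epsilon$, has the same homology as $N\otimes_\cO K$, where $N$ is the $\varpi$-adic completion of $C_*(\cT,Y;\cO_\omega)$.

The complex $N$ is torsion-free and $N/\varpi=C_*(\cT,Y;k)$. So $H_j(N)/\varpi$ injects into $H_j(V,Y;k)$, which by duality is $H^{n-j}_c(V;k)\cong H^{n-j}(W,S;k)$. Let $b$ be the dimension of this space, and choose cycles $z_1,\dots,z_b$ that span $H_j(N)/\varpi$. Every $j$-cycle of $N$ can be written as $\sum c_lz_l+\partial w+\varpi z'$, with $z'$ another cycle. Iterating, and using completeness to sum the resulting series, we see that the $z_l$ generate $H_j(N)$. Hence $\dim_KH_j(N\otimes K)\leq b$.

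After localising at $\ker\epsilon$, the mapping cone of $i$ is a finite free complex. The ranks of its differentials cannot increase when $\epsilon$ is applied. Therefore $\rank_AH_j(D,Y)\leq b$.
\end{proof}

Localising and applying Lemma~\ref{lem:linking} gives the following.

\begin{corollary}\label{cor:obstruction}
Suppose that $n=2q$. Let $\fp=\ol\fp$ be a prime ideal of $A$ such that $A_\fp$ is a discrete valuation ring and $H=H_{q-1}(Y;\cL)_\fp$ is torsion. Then $H$ has a submodule $L\subseteq L^\perp$ such that $L^\perp/L$ is generated by $r\cdot\dim_kH^q(W,S;k)$ elements.\qed
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $S$ be the spine. By duality $H_*(V,Y;\Z)\cong H^{2q-*}(W,S;\Z)=0$. So $\omega$ extends to a character of $V$, and this extension does not extend to $W$. We may thus apply Theorem~\ref{thm:duality} with $r=1$, with $\rho=\phi$, and with $A=A_m$ for any $m$.

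Since $H^*(W,S;k)=0$, the modules $H_*(D,Y)$ are torsion, and hence so are the modules $H^*(D)$. Therefore both $D$ and the mapping cone of $i$ are acyclic over $\Frac(A)$. So $C_*(Y;\cL)$ is acyclic over this field too. It follows that $H_*(Y;\Lambda)$ is torsion.

For an irreducible $p\in\Lambda$ let $\nu(p)$ be the length of $H_{q-1}(Y;\Lambda)_{(p)}$, so that $\Delta\doteq\prod p^{\nu(p)}$. Poincar\'e duality for $Y$ and the universal coefficient theorem over $\Lambda_{(p)}$ give $\nu(p)=\nu(\ol p)$. It remains to show that $\nu(p)$ is even when $\ol p\doteq p$. Choose $m$ and $\fp$ using Lemma~\ref{lem:prime}. Then $\Lambda_{(p)}\subseteq(A_m)_\fp$ is an extension of discrete valuation rings with a common uniformiser, so $H=H_{q-1}(Y;\cL)_\fp$ has length $\nu(p)$. By Corollary~\ref{cor:obstruction} it has a submodule $L=L^\perp$. As the linking form is nonsingular, the length of $H$ is twice that of $L$.
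\end{proof}

\section{Manifolds with prescribed boundary}\label{sec:construction}

Let $M$ be a closed, connected, smooth $(2q-2)$-manifold, $q\geq2$, and from now on let $E\to M$ be a $D^2$-bundle with oriented total space. Write $G=\pi_1(\partial E)$, and let $f\in G$ be the class of a circle fibre. Set $t=-1$ if $\cO=\Z_2$, and $t=\exp(s)$ if $\cO=\Q[[s]]$.

\begin{definition}\label{def:realise}
Let $\Psi$ be a $(-1)^q$-hermitian matrix over $\Z[G]$. A compact, oriented, smooth $2q$-manifold $W$ \emph{realises} $\Psi$ if there are a homotopy equivalence $W\to M$ and a cobordism $Z$ from $\partial E$ to $\partial W$ with the following properties.
\begin{enumerate}
\item The cobordism $Z$ is obtained by attaching $q$-handles along null-homotopic spheres in $\partial E$. Their cores, capped off by null-homotopies, have equivariant intersection matrix~$\Psi$.
\item\label{item:compatible} The maps $\pi_1(\partial W)\to\pi_1(W)\cong\pi_1(M)$ and $\pi_1(\partial W)\to\pi_1(Z)=G\to\pi_1(M)$ agree.
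\end{enumerate}
\end{definition}

The map $\pi_1(\partial W)\to G$ is onto, since $q\geq2$. By~\eqref{item:compatible}, a character of $\partial E$ that sends $f$ to $t$ determines a character of $\partial W$ that does not extend to $W$.

\begin{lemma}\label{lem:presentation}
Suppose that $W$ realises $\Psi$. Let $R$ be a commutative $K$-algebra with involution, and let $\psi\colon G\to\GL_r(R)$ be unitary with $\psi(f)=t\Id$. Then $H_{q-1}(\partial W;R^r)\cong\coker\psi(\Psi)$. If $R$ is a discrete valuation ring and $\det\psi(\Psi)\neq0$, then the linking form is, up to sign, the one presented by $\psi(\Psi)$.
\end{lemma}

\begin{proof}
Since $t-1$ is invertible in $R$, the circle fibres are acyclic, and hence so is $\partial E$. Thus $H_*(Z;R^r)\cong H_*(Z,\partial E;R^r)$ is free and concentrated in degree $q$, and $H_q(Z,\partial W;R^r)$ is its conjugate dual. In the exact sequence
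\[
H_q(Z;R^r)\to H_q(Z,\partial W;R^r)\to H_{q-1}(\partial W;R^r)\to0
\]
the first map is the adjoint of the intersection form $\psi(\Psi)$. This proves the first statement. The second is the usual description of the linking form of a boundary as the inverse of the intersection form.
\end{proof}

\begin{proposition}\label{prop:four}
Let $M=\Sigma$ be a surface with $\chi(\Sigma)\leq0$. Let $N\geq1$ and let $\lambda=b+\ol b$ for some $b\in\Z[G]$. Then the block sum of $N$ copies of
\[
\begin{pmatrix}2-f-f^{-1}&1\\1&\lambda\end{pmatrix}
\]
is realised by a $4$-manifold $X(\lambda,N)$. This manifold has the same integral intersection form as $E$, and it is obtained from a $1$-handlebody by attaching one $2$-handle.
\end{proposition}

\begin{proof}
Write $E$ as a $1$-handlebody $E_1$, the part lying over a punctured copy of $\Sigma$, together with a $2$-handle attached along a framed knot $J\subseteq\partial E_1$. A meridian of $J$ is a fibre of $\partial E$. The universal cover of $\partial E$ is $\R^3$. So a framed link in $\partial E$ with null-homotopic components has an equivariant linking matrix over $\Z[G]$, and this is the intersection matrix of the trace of surgery on the link. We construct a suitable link in $\partial E_1\sm J$.

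Choose disjoint balls $Q_1,\dots,Q_N\subseteq\partial E_1$, each meeting $J$ in an unknotted arc. Let $T_j\subseteq Q_j\sm J$ be a tubular neighbourhood of a meridian of $J$, and let $U_j\subseteq T_j$ be the untwisted Whitehead double of that meridian, with the zero framing. The curve $U_j$ is unknotted in $Q_j$, so it bounds a disc $d_j\subseteq Q_j$, which we take to be transverse to $J$. Let $P_j^0\subseteq T_j$ be a small meridian of $U_j$ that meets $d_j$ once.

In each component of the preimage of $T_j$ in $\R^3$, the lifts of $U_j$ form an infinite chain, in which consecutive lifts have linking number $\pm1$ and other pairs are unlinked. Lifts of our curves that lie in different components of the preimage of $\bigcup T_j$ have linking number zero, since each lift is null-homologous in its own component. The zero framing of $U_j$ is given by a Seifert surface in $T_j$, so the coefficients of the equivariant self-linking of $U_j$ sum to zero. With the appropriate sign of clasp, this self-linking is therefore $2-f-f^{-1}$. For suitable orientations and lifts, the equivariant linking number of $U_j$ with $P_j^0$ is $1$.

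Now change $P^0_j$ to a curve $P_j$ by pushing out thin fingers and clasping them with $P^0_j$ itself. A finger following a loop that represents $\gamma\neq1$ adds $\pm(\gamma+\gamma^{-1})$ to the nonconstant part of the self-linking, where the sign is that of the clasp. The constant term can be set freely by the choice of framing. So we can arrange that $P_j$ has self-linking $\lambda$. The other entries of the matrix are unchanged, because the modification is a homotopy in the complement of the other components. We may keep the fingers disjoint from all the discs $d_l$. Indeed $\partial E_1\sm(J\cup\bigcup d_l)$ is connected, and it contains $\partial E_1\sm(J\cup\bigcup Q_l)$, whose fundamental group surjects onto $G$. Let $Z$ be the trace of surgery on $\bigcup(U_j\cup P_j)\subseteq\partial E$.

To define $X=X(\lambda,N)$, regard the $U_j$ as dotted circles. That is, push the interiors of the $d_j$ into $E_1$ and remove their tubular neighbourhoods. Then attach $2$-handles along $J$ and the $P_j$, with the given framings. The boundary of $X$ is the upper boundary of $Z$.

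Removing the discs produces a $1$-handlebody with fundamental group $\pi_1(E_1)*\langle m_1,\dots,m_N\rangle$, where $m_j$ is a meridian of $U_j$. The curve $P_j$ is homotopic to $m_j$. The curve $J$ represents its original word in $\pi_1(E_1)$, since $\pi_1(Q_j\sm U_j)\cong\Z$ and $J$ meets $d_j$ algebraically zero times. Hence $X\simeq\Sigma$, by a map that kills the $m_j$. When $\Sigma$ is orientable, the handle attached along $J$ generates $H_2(X)$ and has the same self-intersection as in $E$. The two maps in Definition~\ref{def:realise}\eqref{item:compatible} agree on the fundamental group of the complement of the whole link in $\partial E_1$, and this group surjects onto $\pi_1(\partial X)$. Finally, $P_j$ meets $d_j$ once and misses the other discs, so each new $2$-handle cancels a new $1$-handle.
\end{proof}

\begin{proposition}\label{prop:high}
Let $q\geq3$, let $M$ be oriented, and let $E=M\times D^2$, so that $G=\pi\times\langle f\rangle$ with $\pi=\pi_1(M)$. Let $b,b'\in\Z[G]$, and suppose that $b$ maps to zero in $\Z[\pi]$. Then some manifold $W$ realises
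\[
\Psi=\begin{pmatrix}b+(-1)^q\,\ol{b}&1\\(-1)^q&b'+(-1)^q\,\ol{b'}\end{pmatrix}.
\]
\end{proposition}

\begin{proof}
The construction in the proof of~\cite[Theorem~5.8]{Wall} does not require the form to be nonsingular; compare~\cite[\S1]{CS74}. It attaches two $q$-handles along null-homotopic spheres to give a normal cobordism $Z\to\partial E\times[0,1]$ starting at the identity map. The capped off cores $e,e'$ have intersection matrix $\Psi$ and self-intersections $b,b'$.

The manifold $W_1=E\cup Z$ is homotopy equivalent to $M\vee S^q\vee S^q$. In $W_1$ the self-intersection of $e$ vanishes. So by~\cite[Theorem~5.2]{Wall} we may do surgery on $e$ in the interior of $W_1$, compatibly with the map to $M$. Let $W$ be the result and $T$ the trace. Then $\partial W=\partial W_1$, and $\pi_1(W)=\pi$ since $q\geq3$.

Write $K_j(-)=H_{j+1}(M,-;\Z[\pi])$. We have $T\simeq M\vee S^q$, so $K_*(T)$ is freely generated by $e'$. Up to homotopy $T$ is also obtained from $W$ by attaching a $q$-cell, and the map $K_q(T)\to H_q(T,W;\Z[\pi])\cong\Z[\pi]$ is given by intersection with $e$. This map is an isomorphism. Hence $K_*(W)=0$, and $W\to M$ is a homotopy equivalence.
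\end{proof}

\section{Proofs of Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:C}}\label{sec:proofs}

For $c\in K^\times$, define
\[
\Delta_c(x,y)=1-c\,(x+x^{-1}+y+y^{-1})\in\Lambda=K[x^{\pm1},y^{\pm1}].
\]
If $\ol c=c$ then this polynomial is fixed by the involution.

\begin{lemma}\label{lem:irreducible}
The polynomial $\Delta_c$ is irreducible.
\end{lemma}

\begin{proof}
Up to a unit it is $y^2-wy+1$, where $w=c^{-1}-x-x^{-1}$. If it were reducible then it would have a root $u\in K[x^{\pm1}]$. This root would be a unit, and hence a monomial. But then $w=u+u^{-1}$ would have at most two terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\cO=\Z_2$ and $t=-1$. Let $E\to\Sigma$ be a disc bundle with oriented total space, having the prescribed Euler number if $\Sigma$ is orientable. Since $\chi(\Sigma)\leq0$, the surface has a torus or a Klein bottle as a connected summand. Set $\kappa=1$ or $\kappa=-1$ accordingly. The group $G$ is generated by $f$ and by elements $\alpha,\beta,\gamma_1,\dots,\gamma_l$. The relations say that each generator conjugates $f$ to $f^{\pm1}$, and that
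\[
\alpha\beta\alpha^{-1}\beta^{-\kappa}\,w(\gamma_1,\dots,\gamma_l)=f^{\eta}
\]
for some word $w$ and some integer $\eta$. Killing $f^2$ and the $\gamma_j$ gives a quotient
\[
\Gamma=\big(\Z\langle\beta\rangle\times(\Z/2)\langle f\rangle\big)\rtimes\Z\langle\alpha\rangle,\qquad\alpha\beta\alpha^{-1}=\beta^\kappa f^\eta,
\]
in which $f$ and $\alpha^2$ are central. Let $N$ be odd.

\underline{The case that $\kappa=1$ and $\eta$ is even:} Here $\Gamma\cong\Z^2\times\Z/2$. Let $\lambda=\alpha+\alpha^{-1}+\beta+\beta^{-1}$ and $X=X(\lambda,N)$. Define $\psi\colon G\to\Gamma\to\Lambda^\times$ by $\alpha\mapsto x$, $\beta\mapsto y$, and $f\mapsto-1$. On $\partial X$ this has the form $\omega\otimes\phi$, where $\phi\colon\pi_1(X)\to\Z^2$ and $\omega$ is a $\{\pm1\}$-valued character that does not extend to $X$. By Lemma~\ref{lem:presentation},
\[
H_1(\partial X;\Lambda)\cong(\Lambda/\Delta_4)^N.
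\]
The self-conjugate irreducible polynomial $\Delta_4$ has odd multiplicity in the order of this module, whereas it has even multiplicity in any nonzero product $\Phi\ol\Phi$. By Theorem~\ref{thm:D}, $X$ has no topological spine.

\underline{The remaining cases:} Put $\xi=\alpha^2$ and $\zeta=\alpha^2\beta$. Let $\lambda=\xi+\xi^{-1}+\zeta+\zeta^{-1}$ and $X=X(\lambda,N)$. The elements $\xi,\zeta,f$ generate an index two subgroup $\Z^2\times\Z/2$ of $\Gamma$. Let $G'$ be its preimage in $G$, and define $\psi\colon G'\to\Lambda^\times$ by $\xi\mapsto x$, $\zeta\mapsto y$, and $f\mapsto-1$.

The subgroup $G'$ contains $f$, so it determines double covers $E'$ and $X'$ of $E$ and $X$. The matrix $\Psi$ realised by $X$ has entries in $\Z[G']$. Each handle of $Z$ has two lifts to the double cover, and so, with respect to $E'$, the manifold $X'$ realises $\Psi\oplus\alpha\Psi\alpha^{-1}$. In $\Gamma$, conjugation by $\alpha$ fixes $\xi$ and $f$, while
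\[
y':=\psi(\alpha\zeta\alpha^{-1})=\begin{cases}-y&\text{if }\kappa=1,\\(-1)^\eta x^2y^{-1}&\text{if }\kappa=-1.\end{cases}
\]
By Lemma~\ref{lem:presentation},
\[
H_1(\partial X';\Lambda)\cong\big(\Lambda/\Delta_4(x,y)\big)^N\oplus\big(\Lambda/\Delta_4(x,y')\big)^N.
\]
The polynomial $\Delta_4(x,y')$ is irreducible, being the image of $\Delta_4(x,y)$ under an automorphism of $\Lambda$. Both polynomials have constant term $1$ and support symmetric about the origin, so they could only be associates if they were equal, which they are not. So $\Delta_4(x,y)$ again has odd multiplicity in the order, and by Theorem~\ref{thm:D} the manifold $X'$ has no topological spine. The preimage of a topological spine of $X$ would be one, so $X$ has none either.

It remains to see that infinitely many homeomorphism types occur as $N$ varies. Reduce the coefficients modulo a maximal ideal of $\Lambda$ that contains $\Delta_4$. This gives a rank one local system over a field, on $\partial X$ or on a double cover, whose first homology has dimension at least $N$. For a fixed closed $3$-manifold such dimensions are bounded by twice the number of edges in a triangulation. So each homeomorphism type occurs for only finitely many $N$.
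\end{proof}

For Theorem~\ref{thm:B} a parity argument is not enough. We use a nonabelian representation to make the linking form definite.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\cO=\Q[[s]]$ and $t=\exp(s)$. Let $\Sigma$ have genus $g$ and let $E=\Sigma\times D^2$, so that $G=\pi_1(\Sigma)\times\langle f\rangle$. Since $g\geq2$, there is a surjection from $\pi_1(\Sigma)$ to the free group of rank two. Let $\alpha,\beta\in\pi_1(\Sigma)$ map to a basis. Put
\[
\lambda=(f-f^{-1})(\alpha-\alpha^{-1}+\beta-\beta^{-1}),
\]
which is $b+\ol b$ for $b=f(\alpha-\alpha^{-1}+\beta-\beta^{-1})$. Choose $N>4(h-g)$, and let $X=X(\lambda,N)$ and $Y=\partial X$.

Let $A=K\langle w\rangle$ be the Tate algebra of power series whose coefficients tend to zero, with $\ol w=-w$ and $\epsilon(w)=0$. This is a coefficient algebra and a principal ideal domain. Set $c=2(2-t-t^{-1})(t-t^{-1})\in K^\times$ and $z=w/c$. Then $\ol c=-c$, so $\ol z=z$. Define a representation $\rho$ of $\pi_1(X)$, factoring through the free group, by
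\[
\rho(\alpha)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad\rho(\beta)=\begin{pmatrix}1&0\\-z&1\end{pmatrix},\qquad\text{and put}\quad\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The matrices $\rho(\alpha)$ and $\rho(\beta)$ have determinant one and self-conjugate entries, so they preserve the nonsingular hermitian form $s\Omega$. Clearly $\epsilon\circ\rho$ is trivial.

Extend $\rho$ to a representation $\psi$ of $G$ by $\psi(f)=t\Id$. Then $\psi(\lambda)=2z(t-t^{-1})\Omega$, and so $\psi((2-f-f^{-1})\lambda)=w\Omega$. By Lemma~\ref{lem:presentation},
\[
H:=H_1(Y;A^2)\cong\coker(\Id-w\Omega)^N\cong(A/\fp)^N,\qquad\text{where }\fp=(1+w^2).
\]
By Weierstrass division $A/\fp$ is the field $\Q(\sqrt{-1})((s))$. Its involution negates both $\sqrt{-1}$ and~$s$. The $N$ blocks of the presentation matrix are identical, so over $A_\fp$ the linking form is
\[
(u,v)\mapsto\frac{c'}{1+w^2}\sum_{j=1}^Nu_j\ol{v_j}
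\]
for some nonzero $c'\in A/\fp$. Given $u\neq0$, let $s^l$ be the lowest power of $s$ that occurs in any $u_j$, and let $u_{j,l}\in\Q(\sqrt{-1})$ be its coefficient in $u_j$. The coefficient of $s^{2l}$ in $\sum u_j\ol{u_j}$ is $(-1)^l\sum|u_{j,l}|^2$, with the complex absolute value, and this is nonzero. So the only submodule of $H$ with $L\subseteq L^\perp$ is $L=0$.

Now let $S\subseteq X$ be an embedded closed, connected, orientable surface of genus $h'$ that is not null-homologous, and write $V=X\sm S$. The map $S\to X\simeq\Sigma$ has nonzero degree. So $H^*(X;\Q)\to H^*(S;\Q)$ is injective in degree one and is an isomorphism in all other degrees. In particular $\dim H^2(X,S;\Q)=2h'-2g$. By duality $H_j(X,Y;\Q)\to H_j(X,V;\Q)$ is an isomorphism for $j\leq2$, and by the five lemma so is $H_1(Y;\Q)\to H_1(V;\Q)$. Hence the class $\pi_1(Y)\to G\to\langle f\rangle=\Z$ extends to some $\theta\in H^1(V;\Q)$.

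The character $\omega=\exp(s\theta)$ of $V$ does not extend to $X$, and $\omega\otimes\rho$ restricts to $\psi$ on $Y$. Apply Corollary~\ref{cor:obstruction} with $r=2$. Since $L=0$, the module $H=L^\perp/L$ is generated by $4(h'-g)$ elements. Thus $4(h'-g)\geq N>4(h-g)$, and so $h'>h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\cO=\Q[[s]]$ and $t=\exp(s)$. Choose a surjection $\phi\colon\pi_1(M)\to\Z^2$ and elements $\alpha,\beta$ with $\phi(\alpha)=x$ and $\phi(\beta)=y$. Let $W$ be given by Proposition~\ref{prop:high}, with
\[
(b,b')=\begin{cases}(1-f,\ \alpha+\beta)&\text{if $q$ is even,}\\ \big(f-1,\ f(\alpha+\alpha^{-1}+\beta+\beta^{-1})\big)&\text{if $q$ is odd.}\end{cases}
\]
Let $\omega$ be the character that is trivial on $\pi_1(M)$ and sends $f$ to $t$. By Lemma~\ref{lem:presentation}, the order of $H_{q-1}(\partial W;\Lambda)$ is $\Delta_c$, where $c=2-t-t^{-1}$ if $q$ is even and $c=-(t-t^{-1})^2$ if $q$ is odd. This is irreducible by Lemma~\ref{lem:irreducible}, so it is not of the form $\Phi\ol\Phi$. By Theorem~\ref{thm:D}, $W$ has no topological spine.
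\end{proof}

\begin{remark}\label{rem:finite}
The manifolds in Theorem~\ref{thm:A} have one $0$-handle, $2-\chi(\Sigma)$ handles of index one, and one $2$-handle. Among oriented manifolds of this form, the hypothesis $\chi(\Sigma)\leq0$ is sharp. For $\Sigma=S^2$ the manifold is a knot trace, and the cone on the knot completes the core of the $2$-handle to a spine.

For $\Sigma=\RP^2$ one can use Giffen's construction. The attaching circle in $\partial(S^1\times D^3)$ has the form $u\mapsto(2u+p(u),v(u))$, for $u\in S^1=\R/\Z$ and maps $p\colon S^1\to\R$ and $v\colon S^1\to S^2$. Embed a half-open annulus by
\[
(u,\tau)\mapsto\big(2u+p(u)+\tau,\ e^{-\tau}v(u)\big),\qquad\tau\geq0.
\]
Use the new coordinates $\tau'=\tau+p(u)$ and $u'=u+\tau'/2$ on the annulus. As $\tau'\to\infty$ the embedding converges uniformly to $u'\mapsto(2u',0)$. So the closure of the annulus is a M\"obius band with core $S^1\times\{0\}$, and its union with the core of the $2$-handle is a topological spine. A spineless example for $S^2$ or $\RP^2$ would therefore have to be of a different form from ours.
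\end{remark}

\end{document}
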